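\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\SEP}{\mathrm{SEP}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Cutoff with repeated cards]{Cutoff for riffle shuffles of a sorted deck with repeated cards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assaf, Diaconis and Soundararajan gave a `rule of thumb' for the separation distance after riffle shuffling a sorted deck in which each label occurs at least three times. We remove this hypothesis and make the error decay exponentially in the multiplicities. We then treat total variation. Every sorted deck has a cutoff, which we locate to within a bounded number of shuffles, and the profile is Gaussian when no single part of the deck dominates. For $n$ cards divided equally among $m$ labels the cutoff is at $\log_2\max(m^{3/2},n^{1/2}m^{3/4})$ shuffles.
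\end{abstract}

\maketitle

\section{Introduction}

A player who looks only at ranks, or only at colors, should need fewer shuffles than one who looks at everything. How many fewer? We answer this question for the Gilbert--Shannon--Reeds model and for every deck that starts in order.

Our deck has $n\ge3$ cards and $m\ge2$ labels, with $D_1$ cards labelled $1$ on top, then $D_2$ cards labelled $2$, and so on. An \emph{$a$-shuffle} cuts it multinomially into $a$ packets and interleaves these uniformly at random. An $a$-shuffle followed by an $a'$-shuffle is an $aa'$-shuffle \cite{BD}, so $k$ riffle shuffles correspond to $a=2^k$. Let $Q_a$ be the law of the resulting word $w$ of labels, let $U$ be the uniform law, and put
\[
\TV(a)=\frac12\sum_w|Q_a(w)-U(w)|,\qquad
\SEP(a)=\max_w\Big(1-\frac{Q_a(w)}{U(w)}\Big).
\]
Since shuffling preserves $U$, we have $\TV(aa')\le\TV(a)$.

For distinct cards, Bayer and Diaconis \cite{BD} found the total variation cutoff at $\frac32\log_2n$ shuffles, along with its profile. Conger and Viswanath \cite{CV1,CV2} took up repeated cards, giving exact formulae and Monte Carlo estimates. Assaf, Diaconis and Soundararajan \cite{ADS1,ADS2} found the total variation asymptotics for a single tracked card. For general decks they worked with separation. Their main theorem says that if every $D_i\ge d\ge3$, then
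\begin{equation}\label{rot}
1-\SEP(a)=(1+\eta)R(a),\qquad
R(a)=\frac{n!\,a^{-n}}{(n+m-1)!}\sum_{j=0}^{m-1}(-1)^j\binom{m-1}{j}(a-j)^{n+m-1},
\end{equation}
where
\begin{equation}\label{old}
|\eta|\le\Big(1+\frac{n^2}{3(d-2)(a-m+1)^2}\Big)^{m-1}-1 .
\end{equation}
Conger and Howald \cite{CH} computed the coefficient of $1/a$ in $Q_a(w)$ for a fixed deck; see also \cite{BS}, and \cite{DF} for a survey. More recently, cutoff has been proved for distinct cards under general cuts \cite{SSW} and for repeated cards under random transpositions \cite{Shen}. We know of no earlier determination of the total variation mixing time for riffle shuffles of a general sorted deck, or even of the red-black deck.

Our first result, Theorem \ref{thm:sep}, allows all multiplicities $D_i\ge1$ in \eqref{rot}. It replaces \eqref{old} by a constant times $\sum_i(1+a^2/n^2)^{-(D_i+1)/2}$, whenever this sum is at most $1/2$.

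Our main results concern total variation. Set $D_0=D_{m+1}=1$; sums below with the condition $D_i\ge2$ therefore involve only actual labels. Theorem \ref{thm:cutoff} shows that $\log_2a^*+O(1)$ shuffles are necessary and sufficient for every deck, where
\begin{equation}\label{astar}
a^*=n\max\bigg\{\Big(\sum_{i=0}^m\frac1{D_iD_{i+1}}\Big)^{1/2},\ \Big(\sum_{D_i\ge2}\frac1{D_i^2}\Big)^{1/4}\bigg\}.
\end{equation}
A red-black deck thus needs $\frac12\log_2n$ shuffles, half of what separation requires. There is also a rule of thumb. Put $s=n/a$ and
\begin{equation}\label{sigma}
\sigma^2=\sum_{i=0}^m\frac{s^2}{12D_iD_{i+1}}
+\sum_{D_i\ge2}\frac{s^4}{360D_i(D_i-1)}
+\sum_{D_i,D_{i+1}\ge2}\frac{s^4}{720D_iD_{i+1}},
\end{equation}
and let $\mu$ be the largest single summand in \eqref{sigma}. Theorem \ref{thm:gauss} shows that $\TV(a)=\erf(\sigma/\sqrt8)+o(1)$ as $\mu\to0$.

Section \ref{sec:sep} treats separation. Section \ref{sec:circle} writes $Q_a/U$ in terms of independent random operators on a circle. Section \ref{sec:gauss} derives the Gaussian rule, and Section \ref{sec:cutoff} proves cutoff. Throughout, $C$ and $c$ are positive constants which may change from line to line, and are absolute unless we say otherwise. We use twice the fact that a log-concave density on $\mathbb R$ with variance $v$ is at most $v^{-1/2}$ everywhere, and at least $v^{-1/2}/8$ at its mean \cite[Lemma 5.5]{LV}.

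\section{Separation distance for every deck}\label{sec:sep}

The exact formula \cite[Theorem 4.2]{ADS1}, valid for all $D_i\ge1$, may be written
\begin{equation}\label{exact}
1-\SEP(a)=\frac{n!}{a^n}\,[x^a]\,(1-x)^{m-1}\prod_{i=1}^mF_{D_i}(x),
\qquad F_D(x)=\sum_{r\ge0}\frac{r^D}{D!}x^r .
\end{equation}
For $a\ge m$, replacing the product by $F_{n+m-1}$ gives $R(a)$. The idea of comparing these generating functions comes from the heuristic in \cite{ADS1}; see also \cite{ADS2}. We make the comparison on a contour through the saddle point.

For $\Re z>0$ and $|\Im z|\le\pi$ put $\phi_k=z/(z+2\pi ik)$. Poisson summation gives $F_D(e^{-z})=z^{-D-1}\sum_{k\in\mathbb Z}\phi_k^{D+1}$. The quantity $|z+2\pi ik|^2-|z|^2$ is at least $4\pi^2|k|(|k|-1)$, and at least $2\pi^2k^2$ when $|\Im z|\le\pi/2$. Hence $|\phi_k|\le1$, and for $q\ge2$ Bernoulli's inequality gives
\begin{equation}\label{phi}
\sum_{k\ne0}|\phi_k|^q\le
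\begin{cases}2+C|z|^2/q&\text{if }|\Im z|\le\pi,\\ C|z|^2/q&\text{if }|\Im z|\le\pi/2.\end{cases}
\end{equation}

\begin{theorem}\label{thm:sep}
Consider any sorted deck, and suppose that
\[
\mathcal E=\sum_{i=1}^m\Big(1+\frac{a^2}{n^2}\Big)^{-(D_i+1)/2}\le\frac12 .
\]
Then \eqref{rot} holds with $|\eta|\le C\mathcal E$.
\end{theorem}

\begin{proof}
By convexity $\mathcal E\ge m\exp(-a^2/(nm))$, so the hypothesis forces $a\ge m$. Let $W(z)=\int_0^1e^{-zx}dx$. For $\lambda>0$ let $f$ be the convolution of the gamma density $\lambda^{n+1}x^ne^{-\lambda x}/n!$ with $m-1$ copies of the density $e^{-\lambda x}/W(\lambda)$ on $[0,1]$. The alternating sum in \eqref{rot}, divided by $(n+m-1)!$, is the value at $a$ of the convolution of $x_+^n/n!$ with $m-1$ copies of $1_{[0,1]}$. Therefore
\[
R(a)=n!\,a^{-n}e^{\lambda a}\lambda^{-n-1}W(\lambda)^{m-1}f(a).
\]
Choose $\lambda$ so that $f$ has mean $a$. Then $a\le(n+1)/\lambda+(m-1)/2$, which gives $\lambda\le2(n+1)/a\le\pi n/a$. Since $f$ is log-concave with variance at most $(n+m)/\lambda^2$, we have $f(a)\ge c\lambda/\sqrt n$.

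Put $z=\lambda(1+it)$ and $y=1+t^2$. Cauchy's formula and \eqref{exact} give
\[
\eta R(a)=\frac{n!\,\lambda}{2\pi a^n}\int_{|t|\le\pi/\lambda}
\frac{e^{az}W(z)^{m-1}}{z^{n+1}}\Big(\prod_i\sum_k\phi_k^{D_i+1}-\sum_k\phi_k^{n+m}\Big)dt .
\]
The second sum removes the diagonal terms of the product, among them the term $1$. As $|W(z)|\le W(\lambda)$, we obtain
\begin{equation}\label{eta}
|\eta|\le C\sqrt n\int_{|t|\le\pi/\lambda}y^{-(n+1)/2}\Big(\prod_i(1+\rho_i)-1\Big)dt,
\qquad\rho_i=\sum_{k\ne0}|\phi_k|^{D_i+1}.
\end{equation}

Each term of $\mathcal E$ is at most $1/2$, so $\lambda^2\le CD_i$, and $\rho_i\le C$ by \eqref{phi}. Also $\rho_i\le\tau_iy^{(D_i+1)/2}$, where
\[
\tau_i=\sum_{k\ne0}\Big(1+\frac{\pi^2(2|k|-1)^2}{\lambda^2}\Big)^{-(D_i+1)/2}.
\]
By Bernoulli's inequality the $k$th term here is at most $C/k^2$ times the term $k=1$. Thus $\sum\tau_i\le C\mathcal E$. Using the first bound on $\rho_i$ when $y^{D_i}$ exceeds a large constant, and the second otherwise, we find $1+\rho_i\le(1+C\tau_i)y^{D_i/20}$. At most one $D_i$ exceeds $n/2$, and the corresponding $\rho_i$ is the smallest. Hence
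\[
\prod_i(1+\rho_i)-1\le Cy^{n/20}\sum_{D_i\le n/2}\rho_i\le C\mathcal E\,y^{n/20+n/4+1/2}.
\]
Now \eqref{eta} gives $|\eta|\le C\mathcal E\sqrt n\int(1+t^2)^{-n/5}dt\le C\mathcal E$.
\end{proof}

\begin{remark}
The right side of \eqref{old} is at least $(m-1)n^2/(3da^2)$. For $d\ge3$ we have $\mathcal E\le Cm(n^2/(da^2))^2$, and $\mathcal E\le me^{-da^2/(4n^2)}$ when $a\le n$. The exponent in $\mathcal E$ cannot be raised in general. If $m=2$ and $D_1=d<D_2$ with $d$ odd, then Euler--Maclaurin summation in \eqref{exact} gives
\[
\eta\sim\zeta(-d)\,\frac{n!}{d!\,(n-d-1)!}\,a^{-d-1}\qquad(a\to\infty).
\]
Unlike \eqref{old}, our bound has a constant which we have not evaluated.
\end{remark}

\section{Shuffling on a circle}\label{sec:circle}

Total variation requires control of typical words, so one probability no longer suffices. We use the geometric description of an $a$-shuffle from \cite{BD}. Let $X_1<\dots<X_n$ be the order statistics of $n$ independent uniform points in $(0,a)$, and set $X_0=0$, $X_{n+1}=a$. Place the $l$th card at $X_l$, and reorder the cards by the fractional parts $\{X_l\}$.

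For comparison, let $T_1,\dots,T_n$ be independent and uniform on $\T=\mathbb R/\mathbb Z$, and set $T_0=T_{n+1}=0$. Reordering the cards by the $T_l$ gives a uniform word $w$. Put $\Lambda=Q_a(w)/U(w)$, so that $\TV(a)=\frac12\E|\Lambda-1|$. A \emph{block} is the set of cards with a given label, and $\Sym$ denotes the average over all permutations of the $T_l$ within blocks. We write $\|\cdot\|$ for the $L^2$ norm of a random variable or of a possibly random function on $\T$. Error terms for random variables are in this norm. For $\Re z>0$ and $|\Im z|\le\pi$ define
\[
p(x)=\frac{ze^{-z\{x\}}}{1-e^{-z}},\qquad
\Phi_z=\Sym\prod_{l=1}^{n+1}p(T_l-T_{l-1}).
\]

\begin{proposition}\label{prop:int}
With $z=s(1+it)$ and $\omega(t)=n!\,s\,e^{az}/(2\pi a^nz^{n+1})$, we have
\[
\Lambda=\int_{|t|\le\pi/s}\omega(t)\Phi_z\,dt,\qquad
\int_{\mathbb R}\omega(t)\,dt=1,\qquad
|\omega(t)|\le C\sqrt n\,(1+t^2)^{-n/2}.
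\]
\end{proposition}

\begin{proof}
The vector $(\{X_l\})$ has density $n!\,a^{-n}N_a$, where $N_a$ counts the sequences $0<x_1<\dots<x_n<a$ with $x_l\equiv T_l\pmod 1$. This count depends only on the relative order of the $T_l$, so $\Lambda=n!\,a^{-n}\Sym N_a$. Summing separately over the $n+1$ gaps gives $\sum_ae^{-az}N_a=z^{-n-1}\prod_lp(T_l-T_{l-1})$. Fourier inversion yields the first claim. The others are Laplace inversion and Stirling's formula.
\end{proof}

The function $p$ has Fourier coefficients $\phi_k$. Its $q$-fold convolution is
\[
p_q(x)=\sum_{\ell>0,\ \ell\equiv x}\frac{z^q\ell^{q-1}e^{-z\ell}}{(q-1)!}.
\]
From \eqref{phi}, and directly for $q=1$, we have
\begin{equation}\label{pq}
|p_q|\le C(1+|z|^2/q),\qquad
|p_q-1|\le C|z|^2/q\quad\text{if }q\ge2,\ |\Im z|\le\pi/2 .
\end{equation}
Let $b(x)=\{x\}-\frac12$ and $\kappa(x)=\int b(x+y)b(y)\,dy=\frac12\big(b(x)^2-\frac1{12}\big)$. Both have mean zero, $b$ is odd, $\kappa$ is even, $\|b\|^2=1/12$ and $\|\kappa\|^2=1/720$. For bounded $z$, uniformly on $\T$,
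\begin{equation}\label{taylor}
p=1-zb+z^2\kappa+O(|z|^3).
\end{equation}

\begin{proposition}\label{prop:J}
Let $J_d(x,y)$ be the average of $p(T_1-x)p(T_2-T_1)\cdots p(y-T_d)$ over all orderings of $T_1,\dots,T_d$, and let $\psi_{x,y}(t)=b(t-y)-b(t-x)$. Then, with $\Sym$ acting on $T_1,\dots,T_d$,
\[
J_d(x,y)=\sum_{r=0}^d\frac{z^r}{r!}\,p_{d+1-r}(y-x)\,\Sym\prod_{l=1}^r\psi_{x,y}(T_l).
\]
\end{proposition}

\begin{proof}
If $\ell>0$ and $\ell\equiv y-x$, the interval $(x,x+\ell)$ contains $\ell+\psi_{x,y}(t)$ points congruent to $t$, for almost every $t$. Each choice of such a point for every $T_l$ belongs to exactly one ordering. Hence
\[
J_d(x,y)=\frac{z^{d+1}}{d!}\sum_\ell e^{-z\ell}\prod_{l=1}^d\big(\ell+\psi_{x,y}(T_l)\big).
\]
Expanding the product gives the result.
\end{proof}

Single cards need special care. Regard $T_{n+1}=0$ as one more block of size $1$, and divide the deck into \emph{units} as follows. A block of size $D\ge2$ followed by a singleton forms a \emph{paired} unit with that singleton. Any other block of size $D\ge2$ is a \emph{plain} unit, and any other singleton is a \emph{lone} unit, with $D=1$. Number the units $1,\dots,M$ from the top. If a unit has points $T_k,\dots,T_l$, define
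\[
Kg(x)=\Sym\big[p(T_k-x)p(T_{k+1}-T_k)\cdots p(T_l-T_{l-1})g(T_l)\big].
\]
These operators are independent, and $\Phi_z=(K_1\cdots K_M1)(0)$.

Within a unit, write $T_1,\dots,T_D$ for the points of its first block and $T$ for its singleton, if it has one. Put
\[
\eps=\frac{|z|}{\sqrt D},\qquad h(x)=\frac1D\sum_{l=1}^Db(T_l-x),\qquad
\beta g=\int Kg,\qquad\alpha=\beta1,
\]
and define $\delta$, $u$, $\xi$ and $L$ by the following table.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
\hline
&\delta&u&\xi&Lg\\ \hline
\text{plain}&(1+|z|^2)/D&\eps^4&z^2\Sym\kappa(T_1-T_2)&\frac1D\sum_l(g+z\,b*g)(T_l)\\
\text{paired}&1&\eps^2&zh(T)&g(T)\\
\text{lone}&1&0&0&g(T)\\ \hline
\end{array}
\]
Then $\|zh(x)\|\le\eps$ and $\|\xi\|^2\le Cu$, while $\|Lg\|^2\le C\delta\|g\|^2$ when $\int g=0$.

For the rest of this section assume that $\mu\le1$ and $|z|\le s+\pi$. A lone unit lies at the top of the deck or under a singleton, so \eqref{sigma} shows that $\eps,\delta\le C$ for every unit.

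\begin{proposition}\label{prop:unit}
Uniformly in $x$, we have $\|Kg(x)\|\le C\|g\|$. If $|\Im z|\le\pi/2$, then
\begin{align}
K1(x)&=\alpha-zh(x)+O(\eps^2),\label{K1}\\
\alpha&=1+\xi+O(\eps\sqrt u),\label{alpha}\\
Kg(x)&=Lg+O(\eps\sqrt\delta\,\|g\|)\qquad\text{when }\textstyle\int g=0.\label{Kg}
\end{align}
For the last unit, where $T=0$, we claim these bounds only for $K1$ and $\alpha$.
\end{proposition}

\begin{proof}
We use the orthogonality behind Hoeffding's decomposition \cite{Hoe}. If $F$ depends on $r$ of the $D$ points of a block and has mean zero in each, then
\begin{equation}\label{hoef}
\|\Sym F\|\le\tbinom Dr^{-1/2}\|F\|\le(r/D)^{r/2}\|F\|.
\end{equation}

For a plain unit, Proposition \ref{prop:J} gives
\begin{equation}\label{series}
Kg(x)=\sum_{r=0}^{D-1}\frac{z^r}{r!}\Sym\Big[g(T_D)\,p_{D-r}(T_D-x)\prod_{l=1}^r\psi_{x,T_D}(T_l)\Big].
\end{equation}
The bracket has mean zero in each of $T_1,\dots,T_r$. Split it into its average over $T_D$ and the remainder, and apply \eqref{hoef} to both parts. Since $|\psi|\le1$ and $\binom D{r+1}\ge\binom Dr/(r+1)$, the $r$th term has norm at most
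\[
2\,\frac{r^{r/2}\sqrt{r+1}}{r!}\,\eps^r\|g\|\sup|p_{D-r}|.
\]
The same holds with $p_{D-r}$ replaced throughout by $p_{D-r}-1$. Now $D/(D-r)\le r+1$, so $\sup|p_{D-r}|\le C(r+1)$ by \eqref{pq}. For each fixed $r_0$, the terms with $r\ge r_0$ therefore contribute $O(\eps^{r_0}\|g\|)$. Taking $r_0=0$ proves the first claim.

Let $|\Im z|\le\pi/2$. For $r\le2$, \eqref{pq} and \eqref{taylor} show that $p_{D-r}-1$ is $O(\eps^2)$ if $D-r\ge2$, and $O(\eps)$ if $D-r=1$. Hence
\[
Kg(x)=\frac1D\sum_lg(T_l)+z\Sym\big[g(T_D)\psi_{x,T_D}(T_1)\big]+O(\eps^2\|g\|).
\]
As $b$ is odd, $\Sym b(T_1-T_D)=0$. So $K1(x)=1-zh(x)+O(\eps^2)$, which implies \eqref{K1}. If $\int g=0$, the last bracket differs from $(b*g)(T_1)$ by a function with mean zero in both variables. By \eqref{hoef} this difference contributes $O(|z|\,\|g\|/D)$, and \eqref{Kg} follows.

When $D=2$, \eqref{alpha} is immediate from \eqref{taylor}. When $D\ge3$, integrate \eqref{series} over $x$ with $g=1$. The term $r=0$ gives exactly $1$, and the term $r=1$ gives $O(\eps^3)$. The term $r=2$ gives
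\[
\tfrac12z^2\Sym\big[b(T_1-T_D)b(T_2-T_D)+\kappa(T_1-T_2)\big]+O(\eps^3).
\]
Almost surely $b(T_1-T_2)+b(T_2-T_D)+b(T_D-T_1)=\pm\frac12$. Squaring and symmetrizing shows that the two terms in the bracket have the same symmetrization. This proves \eqref{alpha}.

For a paired unit, $Kg(x)=g(T)J_D(x,T)$. The same estimates, applied to Proposition \ref{prop:J}, give $\|J_D(x,y)\|\le C$ and, for $|\Im z|\le\pi/2$,
\[
J_D(x,y)=1+z\big(h(y)-h(x)\big)+O(\eps^2),
\]
uniformly in $x$ and $y$. All the claims follow. For a lone unit, $Kg(x)=g(T)p(T-x)$ and $\alpha=1$, and they follow from \eqref{taylor}.
\end{proof}

We now multiply the operators. Write $\sigma_z$ for $\sigma$ with $s$ replaced by $|z|$.

\begin{proposition}\label{prop:second}
There is an absolute constant $C_0$ with $\|\Phi_z-1\|\le C_0^m$. If $|\Im z|\le\pi/2$, then
\[
\|\Phi_z-1\|\le C\sigma_z\min\big(C_0^m,\ e^{C\sigma_z^2}\big).
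\]
\end{proposition}

\begin{proof}
The first bound follows from Proposition \ref{prop:unit} and independence. For the second, attach a subscript $j$ to the quantities of unit $j$, and set
\[
v_j=u_j+\delta_{j-1}\eps_j^2,\qquad\delta_0=1.
\]
A plain unit is always followed by a block of size at least $2$. Comparing with \eqref{sigma}, we get $\sum v_j\le C\sigma_z^2$. Also $v_j\le C$.

Write $K_j\cdots K_M1(x)=A_j+V_j(x)$ with $\int V_j=0$, and put $A_{M+1}=1$, $V_{M+1}=0$. Then
\[
A_j=\alpha_jA_{j+1}+\beta_jV_{j+1}.
\]
We have $\E\alpha_j=1$ because $\int p=1$. For $j<M$, rotating all the points of unit $j$ by $t$ fixes $\alpha_j$ and turns $\beta_jg$ into $\beta_j(g(\cdot+t))$. Averaging over $t$ gives $\E\beta_jg=\E\,\overline{\alpha_j}\beta_jg=0$ whenever $\int g=0$. Thus $A_M,\dots,A_1$ is a martingale with mean $1$, and the two terms making up $A_j$ are orthogonal. Proposition \ref{prop:unit} now gives, for some absolute $C_1\ge1$,
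\begin{gather}
\|A_j\|^2\le(1+Cu_j)\|A_{j+1}\|^2+C_1\delta_j\|V_{j+1}\|^2,\notag\\
V_j(x)=-zA_{j+1}h_j(x)+O\big(\eps_j^2\|A_{j+1}\|+\eps_j\sqrt{\delta_j}\,\|V_{j+1}\|\big).\label{V}
\end{gather}
Let $P_j=\|A_{j+1}\|^2+C_1\delta_j\|V_{j+1}\|^2$. Then $\|A_j\|^2\le(1+Cu_j)P_j$ and $\|V_j(x)\|^2\le C\eps_j^2P_j$, so that $P_{j-1}\le(1+Cv_j)P_j$. Since $P_M=1$, every $P_j$ is at most $\Pi=\prod_j(1+Cv_j)$. Finally $\Phi_z=A_1+V_1(0)$, where
\[
\|A_1-1\|^2=\|A_1\|^2-1\le\Pi-1\le C\sigma_z^2\,\Pi,\qquad\|V_1(0)\|^2\le Cv_1\Pi .
\]
As $\Pi\le\min(C^m,e^{C\sigma_z^2})$, the result follows.
\end{proof}

\section{A rule of thumb for total variation}\label{sec:gauss}

We first carry out the integral in Proposition \ref{prop:int}.

\begin{proposition}\label{prop:upper}
There is an absolute $\mu_0>0$ such that, if $n\ge10$, $\mu\le\mu_0$ and $\sigma\le B$, then
\[
\|\Lambda-1\|\le C_B\,\sigma,\qquad\|\Lambda-\Phi_s\|\le C_B(1+s)/\sqrt n .
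\]
Consequently $\TV(a)\le C\sigma$ for every deck and every $a$.
\end{proposition}

\begin{proof}
Choose $t_0$ with $(1+t_0^2)^{1/4}\ge C_0$. We claim that
\begin{equation}\label{tail}
C_0^m\le(1+t^2)^{n/4}\qquad\text{for }|t|\ge\min(t_0,\pi/(2s)).
\end{equation}
This is clear for $|t|\ge t_0$, so suppose that $s>\pi/(2t_0)$. If $\mu_0$ is small, no two consecutive terms of $D_0,\dots,D_{m+1}$ equal $1$. At least $m/2$ blocks then have size at least $2$, and hence size at least $s^2/\sqrt{360\mu_0}$. Thus $n\log(1+t^2)\ge cn/s^2\ge cm/\sqrt{\mu_0}$, which proves \eqref{tail}.

For $z=s(1+it)$ we have $\sigma_z\le(1+t^2)\sigma$. Proposition \ref{prop:second} and \eqref{tail} give
\[
\|\Phi_z-1\|\le C_B(1+t^2)^{1+n/4}\cdot
\begin{cases}\sigma&\text{if }s|t|\le\pi/2,\\ 1&\text{if }\pi/2<s|t|\le\pi.\end{cases}
\]
The integrals over $\mathbb R$ of $|\omega|(1+t^2)^{1+n/4}$ and of $|t\omega|(1+t^2)^{1+n/4}$ are $O(1)$ and $O(n^{-1/2})$ respectively. The range $s|t|>\pi/2$, including the omitted tail of $\int\omega$, therefore contributes $O_B(s/\sqrt n)$. Since $s^2/n\le s^2/D_1\le12\mu$, the first bound follows.

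By Proposition \ref{prop:second}, the analytic function $z\mapsto\Phi_z$ has norm $O_B(1)$ on the disc $|z-s|\le\frac12\min(s,1)$. Cauchy's estimate gives $\|\Phi_z-\Phi_s\|\le C_B(1+s)|t|$ when $|t|\max(s,1)\le1/4$. For the remaining $t$ we have $(1+s)|t|\ge1/4$. So in all cases $\|\Phi_z-\Phi_s\|\le C_B(1+s)|t|(1+t^2)^{1+n/4}$, and integrating gives the second bound.

The final claim is trivial if $\sigma^2>\mu_0$. If $n<10$, it holds because the deck is uniform when no packet has two cards, so that $\TV(a)\le\binom n2/a\le C\sigma$.
\end{proof}

\begin{theorem}\label{thm:gauss}
Along any sequence of sorted decks and values of $a$ with $\mu\to0$,
\[
\TV(a)=\erf\big(\sigma/\sqrt8\big)+o(1).
\]
\end{theorem}

\begin{proof}
Passing to a subsequence, suppose that $\sigma\to\sigma_\infty\in[0,\infty]$. The case $\sigma_\infty=0$ follows from Proposition \ref{prop:upper}. Doubling $a$ decreases $\mu$ and divides $\sigma$ by a factor between $2$ and $4$. So if $\sigma_\infty=\infty$, then for any fixed $B$ we may replace $a$ by a multiple for which $B\le\sigma\le4B$. By monotonicity this case follows from the remaining one, on letting $B\to\infty$.

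Assume then that $0<\sigma_\infty<\infty$, and let constants depend on $\sigma_\infty$. Here $n\to\infty$ and $s/\sqrt n\to0$, so $\|\Lambda-\Phi_s\|\to0$. We use the proof of Proposition \ref{prop:second} with $z=s$. The $P_j$ are bounded, $\sum v_j\le C$, and $v_j$ and $\eps_j$ tend to $0$ uniformly in $j$. In particular $\Phi_s=A_1+o(1)$, $A_M=1+o(1)$ and $\|V_j\|\le C\eps_j$.

For $j<M$ let $\chi_j=-sL_jh_{j+1}$. By \eqref{V}, $V_{j+1}=-sA_{j+2}h_{j+1}+o(\eps_{j+1})$. Together with \eqref{alpha} and \eqref{Kg}, this gives
\begin{equation}\label{step}
A_j-A_{j+1}=A_{j+1}\xi_j+A_{j+2}\chi_j+e_j,\qquad\|e_j\|^2=o(v_j+v_{j+1}),
\end{equation}
uniformly in $j$. Each term on the right has mean zero given the units after $j$.

The variables $\xi_j$ and $\chi_j$ are averages over pairs of cards. Indeed, $\chi_j$ is the average of $f(T'-T)$, with $T$ in the last block of unit $j$ and $T'$ in the first block of unit $j+1$. Here $f=-sb-s^2\kappa$ if unit $j$ is plain, and $f=-sb$ otherwise. All the kernels have mean zero in each variable, so different pairs are uncorrelated. Using the norms of $b$ and $\kappa$, we see that $\sum_{j<M}(\|\xi_j\|^2+\|\chi_j\|^2)$ reproduces \eqref{sigma}. The exceptions are a bounded number of summands at the two ends of the deck, and the summands $s^4/(360D(D-1))$ of paired units, which are $o(u_j)$. Hence
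\begin{equation}\label{var}
\sum_{j<M}\big(\|\xi_j\|^2+\|\chi_j\|^2\big)\to\sigma_\infty^2 .
\end{equation}
In a fourth moment, only terms in which each point that appears does so at least twice survive. Counting these gives $\E\xi_j^4\le Cu_j^2$ and $\E\chi_j^4\le Cv_{j+1}^2$ for $j<M-1$.

Fix $r$, and split $\{1,\dots,M-1\}$ into at most $r$ intervals $I$ with $\sum_{j\in I}v_j\le C/r$. For $I=\{k,\dots,l\}$ let $S_I=\sum_{j=k}^l\xi_j+\sum_{j=k}^{l-1}\chi_j$. The $S_I$ are independent. Summing \eqref{step} gives $A_k=A_{l+1}(1+S_I)+e_I$, where
\[
e_I=\sum_{j=k}^l(A_{j+1}-A_{l+1})\xi_j+\sum_{j=k}^{l-1}(A_{j+2}-A_{l+1})\chi_j+A_{l+2}\chi_l+\sum_{j=k}^le_j .
\]
Each sum has orthogonal terms, and $\|A_j-A_{l+1}\|^2\le C/r+o(1)$ for $k\le j\le l+1$. Thus $\|e_I\|^2\le C/r^2+o(1)$.

Let $\Delta$ be $A_k$ minus the product of $1+S_{I'}$ over $I$ and all later intervals. Let $\Delta'$ be the same quantity for the next interval, or $A_M-1$ if there is none. Then $\Delta-\Delta'=\Delta'S_I+e_I$ has mean zero given the later units, so
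\[
\|\Delta\|^2\le(1+C/r)\|\Delta'\|^2+2\|e_I\|^2.
\]
Iterating, we conclude that
\[
\Big\|\Lambda-\prod_I(1+S_I)\Big\|^2\le C/r+o(1).
\]

Each $S_I$ is a sum of centered $1$-dependent variables whose third absolute moments have sum $o(1)$. Such a sum is asymptotically normal whenever its variance converges \cite[Theorem 2.6]{CS}. Along a subsequence, the $S_I$ therefore converge to independent normal variables. Their variances are $O(1/r)$, and by \eqref{var} they add up to $\sigma_\infty^2$. Letting $r\to\infty$ and expanding $\log(1+S_I)$ to second order, we find that $\Lambda$ converges in law to $\exp(\sigma_\infty Z-\sigma_\infty^2/2)$, with $Z$ standard normal. Since $\|\Lambda\|$ is bounded,
\[
\TV(a)\to\tfrac12\E\big|e^{\sigma_\infty Z-\sigma_\infty^2/2}-1\big|=\erf\big(\sigma_\infty/\sqrt8\big).\qedhere
\]
\end{proof}

\begin{table}[ht]
\caption{Total variation after $k$ shuffles of $52$ cards.}\label{tab:tv}
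\begin{tabular}{l|cccccccc}
\hline
$k$&3&4&5&6&7&8&9&10\\ \hline
distinct cards \cite{BD}&1.00&1.00&.924&.614&.334&.167&.085&.043\\
$\erf(\sigma/\sqrt8)$&1.00&.999&.912&.607&.331&.169&.085&.043\\ \hline
13 ranks of 4 \cite{CV2}&1.00&.481&.215&.105&.052&.026&.013&.007\\
$\erf(\sigma/\sqrt8)$&.912&.467&.217&.106&.052&.026&.013&.007\\ \hline
\end{tabular}
\end{table}

\noindent\textit{Remarks on Table \ref{tab:tv}.}
The first row is exact, and the third is the Monte Carlo estimate of Conger and Viswanath. Theorem \ref{thm:gauss} gives no error bound at $n=52$, but the agreement is close.

\section{Cutoff for the general case}\label{sec:cutoff}

It remains to treat decks in which one summand of \eqref{sigma} is large. In that case one or two labels already reveal that the deck is not mixed.

\begin{proposition}\label{prop:lower}
If $\mu\to\infty$, then $\TV(a)\to1$.
\end{proposition}

\begin{proof}
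Since $\Lambda$ is the symmetrized density of $(\{X_l\})$, we may test with any event that depends only on the set of points of each block. We have $s\to\infty$. Along a subsequence, either $D_i=D_{i+1}=1$ for some $0\le i\le m$, or some block has size $D\ge2$ with $s^2/D\to\infty$. In the second case we may assume $D\le n/2$. Otherwise we pass to a different block at an end of the deck, which is smaller and puts us in one of the two cases again.

Each gap $X_{l+1}-X_l$ has mean less than $1/s$. So in the first case the two points are within $s^{-1/2}$ of each other on $\T$ with probability tending to $1$. In the second case, if $D$ is bounded, the same is true of some two points of the block. For uniform points these events have probability tending to $0$.

Suppose now that $D\to\infty$. Fix a large $B$. By monotonicity we may replace $a$ by a multiple for which $B\le s/\sqrt D\le2B$. Let $x$ and $x+\ell$ be the points $X_l$ just before and just after the block. Then $\ell/a$ has the $\mathrm{Beta}(D+1,n-D)$ law. Thus $\ell$ has mean asymptotic to $D/s$ and variance of order $B^{-2}$, and its density is unimodal and at most $CB$. The density of $\{\ell\}$ is consequently at most $1+CB$.

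For an arc $I$ of $\T$ put $\nu(I)=|I|(1-|I|)$, and let $N(I)$ count the points of the block in $I$. Let $I_0$ be the arc of length $\{\ell\}$ starting at $x$, and put $\nu_0=\nu(I_0)$. Outside an event of probability $O(B^{-1/2})+o(1)$ we have
\[
1\le\ell\le2D/s,\qquad\nu_0\ge B^{-3/2}.
\]
Given $x$ and $\ell$, the points of the block are independent and uniform in $(x,x+\ell)$. Each falls in $I_0$ modulo $1$ with probability $|I_0|+\nu_0/\ell$. Therefore $N(I_0)-D|I_0|$ has mean at least $\frac12B\sqrt D\,\nu_0$ and variance at most $2D\nu_0$. By Chebyshev's inequality, the statistic
\[
H=\sup_{\nu(I)\ge B^{-3/2}}\frac{\big|N(I)-D|I|\big|}{\sqrt D\,\nu(I)^{2/5}}
\]
is at least $\frac14B\nu_0^{3/5}\ge\frac14B^{1/10}$ with probability $1-O(B^{-1/2})-o(1)$.

For uniform points, Donsker's theorem shows that $H$ converges in law to the same functional of a Brownian bridge. The bridge is H\"older continuous of order $2/5$, so this functional is bounded by a finite random variable that does not depend on $B$. Letting $B\to\infty$ completes the proof.
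\end{proof}

\begin{theorem}\label{thm:cutoff}
Let $a^*$ be given by \eqref{astar}. For every sorted deck and every $a$,
\[
\TV(a)\le Ca^*/a .
\]
Along any sequence of sorted decks with $a/a^*\to0$, we have $\TV(a)\to1$. In particular, every sequence of sorted decks with $n\to\infty$ has a cutoff at $\log_2a^*$ shuffles, with a bounded window.
\end{theorem}

\begin{proof}
The third sum in \eqref{sigma} is at most a constant times the second. Hence $\sigma\le Ca^*/a$ when $a\ge a^*$, and the upper bound follows from Proposition \ref{prop:upper}.

If $a/a^*\to0$, then $\sigma\to\infty$. Fix $B$, and choose a multiple $a'$ of $a$ with $B\le\sigma(a')\le4B$. Then $a'/a\to\infty$. Along a subsequence, either $\mu(a')\to0$ or $\mu(a')$ is bounded below. In the first case Theorem \ref{thm:gauss} gives
\[
\TV(a)\ge\TV(a')\ge\erf(B/\sqrt8)-o(1).
\]
In the second case $\mu(a)\ge(a'/a)^2\mu(a')\to\infty$, and Proposition \ref{prop:lower} applies. As $B$ is arbitrary, $\TV(a)\to1$. Finally $a^*\ge n/\sqrt{D_1}\ge\sqrt n$, so $\log_2a^*\to\infty$.
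\end{proof}

\begin{corollary}\label{cor:equal}
If every $D_i$ equals $n/m$, the cutoff is at
\[
\log_2\max\big(m^{3/2},\,n^{1/2}m^{3/4}\big)
\]
shuffles. As $m\to\infty$, uniformly in $n$ and $a$,
\[
\TV(a)=\erf\big(\sigma_0/\sqrt8\big)+o(1),\qquad
\sigma_0^2=\frac{m^3}{12a^2}+\frac{n^2m^3}{240a^4}.
\]
\end{corollary}

\begin{proof}
The maximum is within a constant factor of $a^*$. With $D=n/m$ we have $\sigma_0^2=mD^{-2}(s^2/12+s^4/240)$. If $\sigma_0$ is bounded, then $s^2/D=O(m^{-1/2})$, so $\mu\to0$ and $\sigma^2-\sigma_0^2\to0$. Theorem \ref{thm:gauss} then applies. If $\sigma_0\to\infty$, then $a/a^*\to0$ and Theorem \ref{thm:cutoff} applies.
\end{proof}

\begin{remark}
Taking $m=n$ recovers the limit theorem of \cite{BD}. For $m=n^\gamma$ the number of shuffles is $\max(\frac12+\frac34\gamma,\frac32\gamma)\log_2n$, which changes form at $\gamma=2/3$. The first sum in \eqref{sigma} is the variance of the $1/a$ term of \cite{CH}. That term alone predicts too few shuffles when $m\to\infty$ and $m=o(n^{2/3})$. In this range the bias that lasts longest is measured by $\kappa$, the kernel of Watson's test for uniformity on a circle \cite{Wat}.
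\end{remark}

\begin{remark}
We have not identified the profile inside the window when $\mu$ stays away from $0$, as it does for bounded $m$. Also, as in the rule of thumb of \cite{ADS1}, the deck starts in order. Other initial arrangements can mix at different rates \cite{ADS1,CV1} and are not treated here.
\end{remark}

\end{document}
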